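# Transmutation kernels and the bispectral problem for Jacobi operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the three-term recurrence operators whose eigenfunctions also satisfy a differential or difference equation, of arbitrary order, in the spectral variable. Each of them arises by finitely many Darboux transformations from the Hahn operator, the Wilson operator or a degeneration of these. This is a discrete analogue of the theorem of Duistermaat and Grünbaum. For differential equations we also find the possible starting points and factorisation parameters, which is the classification asked for in a conjecture of Grünbaum and Yakimov. The proof uses the poles of a triangular transmutation kernel to construct an intertwining operator of finite order.

## 1. Introduction

The Airy and Bessel functions are eigenfunctions of a Schrödinger operator, and they also solve a differential equation in the spectral variable. Duistermaat and Grünbaum [4] proved that all other Schrödinger operators with this property are Darboux transforms of Bessel operators. The discrete version of their problem asks for all solutions of

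$$\psi_{n+1}+b_n\psi_n+u_n\psi_{n-1}=\lambda(\omega)\psi_n,\qquad \mathcal B\psi_n=\theta_n\psi_n, \tag{1.1}$$

where $\mathcal B$ is a differential or difference operator in $\omega$ that does not depend on $n$.

For differential operators of order two the problem was solved by Grünbaum and Haine [7]. For orthogonal polynomials and order four it was solved by Krall [16]. Solutions of higher order have been constructed by Darboux transformations from constant coefficient operators [11], Laguerre operators [8], [9] and Jacobi operators [8], [10]. Grünbaum and Yakimov [10] conjectured that the known constructions exhaust the solutions with $\mathcal B$ a differential operator and all $u_n\neq0$. Examples with $\mathcal B$ a difference operator of higher order were found by Durán [5]. To our knowledge no classification is known when both $\mathcal B$ and $\psi_n$ are unrestricted. The aim of this paper is to give one.

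We share the theme of Darboux factorisations and intertwiners with Koelink and Rosengren [15]. They extend a Darboux factorisation of a second order $q$-difference operator to triangular transmutation kernels. They compute the resulting intertwiners on the asymptotically free solution, and they study the dual kernel that represents a multiplication operator on the spectral side. We go in the opposite direction. For an unknown operator, the dual kernel of $\theta_n$ turns out to have no poles, and this controls the poles of the transmutation kernel. The asymptotically free solution then yields an intertwiner with a classical operator, and this intertwiner splits into Darboux transformations.

Several other ingredients are known.

- The commutator form of (1.1) is from [4], and its use together with a wave operator is from Wilson [19].
- The perturbation of an orbit by a parameter $\epsilon$ is from van Hoeij [13].
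- Evenness conditions as in Lemma 3.4 occur in Chalykh [2].
- The sufficiency proof follows the method of [1], [14].
- A reduction to classical operators by intertwiners was carried out for exceptional differential operators in [6].

The results are stated in §2. Intertwiners and classical operators are treated in §3, finite singularities in §4, and infinity in §5. The classification is proved in §6 and refined for differential equations in §7.

We write $K=\mathbb C(z)$, $f^\pm(z)=f(z\pm1)$, $\bar f(z)=f(-z)$ and $Sf=f^+$. The order of growth of $f$ at infinity is $\deg f$. The ring $\mathcal R=K[S,S^{-1}]$ is a domain whose left ideals are principal. The *width* of an operator is the difference between its highest and lowest power of $S$.

An *orbit* is a set $O=x+\mathbb Z\subset\mathbb C$, and $\operatorname{ord}_Of$ is the number of zeros minus the number of poles of $f$ on $O$. We use two elementary facts.

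- We have $f=r/r^-$ for some $r\in K$ if and only if $f(\infty)=1$ and $\operatorname{ord}_Of=0$ for all $O$. Then $f=1+(\deg r)/z+O(z^{-2})$.
- If $g\bar g=1$, then $\tau=g\bar\tau$ for some polynomial $\tau\ne0$. Take $1+g$, or $z$ if $g=-1$, times an even polynomial.

## 2. Statement of main results

A *Jacobi operator* is an operator $L=S+b+uS^{-1}$ with $b,u\in K$ and $u\neq0$. For a polynomial $F=\sum f_{ij}s^it^j$ put $F_L(G)=\sum f_{ij}L^iGL^j$. Let $\mathcal F(L)$ be the set of $G\in\mathcal R$ with $F_L(G)=0$ for some $F\ne0$.

We call $L$ *bispectral* if $\mathcal F(L)$ contains a non-constant polynomial $\Theta(z)$. We call it *differentially bispectral* if $F$ can be taken as a power of $s-t$, that is, if $(\operatorname{ad}L)^N\Theta=0$. Theorem 2.3 shows that these conditions follow from (1.1).

A *Darboux transformation* at $\lambda\in\mathbb C$ is the passage

$$\lambda+(1-\sigma S^{-1})(S-\rho)\ \longmapsto\ \lambda+(S-\rho)(1-\sigma S^{-1}),\qquad \rho,\sigma\in K. \tag{2.1}$$

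The left hand side equals $L$ precisely when

$$\rho+\sigma=\lambda-b,\qquad \sigma\rho^-=u. \tag{2.2}$$

Two Jacobi operators are *equivalent* if they are linked by finitely many Darboux transformations and translations of $z$.

Consider the growth condition

$$\deg b\le2,\qquad \deg\bigl(b(z)^2-4u(z+\tfrac12)\bigr)\le2. \tag{2.3}$$

A Jacobi operator is *classical* if it has one of the following two forms.

- **Linear type.** The coefficients $b,u$ are polynomials satisfying (2.3).
- **Quadratic type.** For a constant $\lambda_0$ and a polynomial $\alpha\neq0$ of degree at most $4$,

$$u=A^-\bar A,\qquad b=\lambda_0-A-\bar A,\qquad A(z)=\frac{\alpha(z)}{2z(2z+1)}. \tag{2.4}$$

Condition (2.3) is automatic for quadratic type. Generically the two types are the Hahn and Wilson difference operators, normalised to have leading coefficient $1$.

**Theorem 2.1.** *A Jacobi operator is bispectral if and only if it is equivalent to a classical operator.*

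For differential equations the relevant growth condition is

$$\deg b\le1,\qquad \deg(b^2-4u)\le1. \tag{2.5}$$

The classical operators satisfying (2.5) are:

- the operators with constant coefficients;
- the Hermite operators, with $b$ constant and $\deg u=1$;
- the Laguerre operators, with $b=\lambda_0-\gamma(2z+1-r_1-r_2)$ and $u=\gamma^2(z-r_1)(z-r_2)$;
- the operators (2.4) with $\alpha=4a(z+r_1)(z+r_2)$, which belong to the Jacobi polynomials;
- the operators (2.4) with $\deg\alpha=1$, which belong to the Bessel polynomials;
- the operators (2.4) with $\alpha$ constant.

**Theorem 2.2.** *A Jacobi operator is differentially bispectral if and only if it is equivalent to one of these operators. If it is not a translate of a classical operator, then up to translation it is obtained by Darboux transformations from*

*(a) an operator with constant coefficients; or*

*(b) a Laguerre operator with $r_1-r_2\in\mathbb Z$, all steps being at $\lambda_0$; or*

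*(c) an operator (2.4) with $\alpha=4a(z+r_1)(z+r_2)$ and $r_1+r_2\in\mathbb Z$ or $r_1-r_2\in\mathbb Z$, all steps being at $\lambda_0$ or $\lambda_0-4a$; or*

*(d) an operator (2.4) with $\alpha$ constant, all steps being at $\lambda_0$.*

Cases (a), (b), (c) are the constructions studied in [11], [9], [10]. So the exhaustion predicted by Grünbaum and Yakimov holds once the family (d) is counted as well. We show in §7 that (d) cannot be left out.

The last result shows that rational coefficients need not be assumed.

**Theorem 2.3.** *Let linearly independent functions $\psi_n(\omega)$ satisfy (1.1) for all large $n$, with $u_n\ne0$ and $\theta_n$ not eventually constant. Assume that either*

*(i) $\lambda(\omega)=\omega$ and $\mathcal B$ is a differential operator of finite order, or*

*(ii) $\lambda(\omega)$ is $\omega$ or $\omega^2$, and $\mathcal B\psi(\omega)=\sum_{|j|\le m}\beta_j(\omega)\psi(\omega+j)$.*

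*Then there are $b,u\in K$ with $b_n=b(n)$ and $u_n=u(n)$ for large $n$, and $S+b+uS^{-1}$ is bispectral. In case (i) it is differentially bispectral.*

In particular, Theorems 2.1 and 2.2 apply to the recurrence operator of any orthogonal polynomials that solve such an equation, whatever its order.

## 3. Intertwining properties

We start with two general lemmas, and then turn to the classical operators.

**Lemma 3.1.** *The set $\mathcal F(L)$ is an algebra containing $L$. So is the subset annihilated by powers of $s-t$.*

*Proof.* The case of sums is clear. Since $\mathcal R$ is a domain, factors of $F$ depending on one variable only may be dropped. Let $F_1,F_2$ annihilate $G_1,G_2$, and send $s^iy^lt^j$ to $L^iG_1L^lG_2L^j$. The ideal generated by $F_1(s,y)$ and $F_2(y,t)$ is sent to zero. It contains their resultant with respect to $y$, which is non-zero. The second statement is the Leibniz rule. ∎

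**Lemma 3.2.** *Let $LD=DL_0$, where $L,L_0$ are Jacobi operators and $D\ne0$. Then $L$ is an integer translate of an operator obtained from $L_0$ by Darboux transformations. Moreover, there are $D'\in\mathcal R$ and a polynomial $f\neq0$ with $D'D=f(L_0)$ and $D'L=L_0D'$.*

*Proof.* Right multiplication by $L_0$ is a $K$-linear map of the finite-dimensional space $\mathcal R/\mathcal RD$, and it commutes with $S$. Its characteristic polynomial $f$ therefore has constant coefficients. The Cayley–Hamilton theorem gives $f(L_0)=D'D$, and then $D'LD=L_0D'D$.

For the first claim use induction on the width of $D$. If $D=dS^m$, the leading coefficients give $d^+=d$, so $L$ is a translate of $L_0$. Otherwise let $\lambda$ be a zero of $f$. The left ideal generated by $D$ and $L_0-\lambda$ is proper, so it is generated by $L_0-\lambda$ or by some $S-\rho$.

In the first case $D=D_1(L_0-\lambda)$ and $LD_1=D_1L_0$. In the second case $D=D_1(S-\rho)$ and $LD_1=D_1L_1$, where $L_1$ is the transform (2.1) of $L_0$. ∎

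Conversely, $S-\rho$ and $1-\sigma S^{-1}$ intertwine the two operators in (2.1), in opposite directions. So equivalent operators admit a non-zero intertwiner after a translation.

For an operator (2.4), the automorphism $S\mapsto AS$ of $\mathcal R$ turns $L$ into

$$H=A(S-1)+\bar A(S^{-1}-1)+\lambda_0 .$$

This operator preserves even polynomials. It is fixed by the automorphism $\iota$ given by $f\mapsto\bar f$, $S\mapsto S^{-1}$. We need two operations on (2.4).

*Flipping a zero.* Replace a factor $z+r$ of $\alpha$ by $r-1-z$. This changes neither $u$ nor $\alpha(-\frac12)$. Hence it changes $A+\bar A$ only by an even polynomial, which is constant if $\deg\alpha\le3$. The leading coefficient of $\alpha$ changes sign.

*The standard step.* The pair $\rho=A$, $\sigma=\bar A$ solves (2.2) at $\lambda_0$. The transformed operator has coefficients $u=A\bar A$ and $b=\lambda_0-A(z)-A(-z-1)$. It is again of the form (2.4) in the variable $y=z+\frac12$. The new polynomial is $\alpha(y+\frac12)$, and $\lambda_0$ is increased by the coefficient of $z^3$ in $\alpha$.

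Put $X=z$ for linear type and $X=z^2$ for quadratic type. The next lemma is a form of Zhedanov's relations [20].

**Lemma 3.3.** *If $L$ is classical, then $X\in\mathcal F(L)$. If (2.5) holds as well, then $(\operatorname{ad}L)^3X=0$.*

*Proof.* We write $\{\cdot,\cdot\}$ for the anticommutator. For linear type let $b=b_2z^2+b_1z+b_*$. Then $[L,z]=S-uS^{-1}$ and

$$[L,[L,z]]+b_2\{L,z\}+b_1L=bb'-2(u^+-u).$$

By (2.3) the right hand side has degree at most $1$. Under (2.5) it is constant and $b_2=0$.

For quadratic type write $b=b_2z^2+b_*+\beta/(4z^2-1)$. A direct calculation shows that

$$[H,[H,X]]-2H^2+4b_2\{H,X\}+(4b_*-b_2)H$$

is multiplication by the function

$$-4(z+1)u^++4(z-1)u-2b^2+8b_2z^2b+(4b_*-b_2)b .$$

This function is an even polynomial, since $H$ and $X$ preserve even polynomials. If $u=u_4z^4+\dots$, its $z^4$-coefficient is $6b_2^2-24u_4=0$. Under (2.5) it is constant and $b_2=0$.

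In both cases, taking the commutator with $L$, respectively $H$, finishes the proof. ∎

From now on $\mathbb F$ is an algebraic closure of $\mathbb C(\lambda)$, where $\lambda$ is an indeterminate unless stated otherwise. Given an orbit $O$, an operator $G=\sum g_kS^k$ acts on vectors $(f_x)_{x\in O}$ over $\mathbb F((\epsilon))$ by the matrix

$$G_{xy}=g_{y-x}(x+\epsilon).$$

We write $v$ for the $\epsilon$-adic valuation. *Integral* means $v\ge0$, and $\equiv$ means congruence modulo $\epsilon$. The orbits $\mathbb Z$ and $\frac12+\mathbb Z$ are called *special*. A vector $h$ on a special orbit is *even* if it is integral and $h_x\equiv h_{-x}$ for all $x$.

**Lemma 3.4.** *Let $O$ be a special orbit on which $\alpha$ has no zero.*

*(i) If $h_x$ is integral for $x\ll0$ and $(H-\mu)h$ is even for some $\mu\in\mathbb F$, then $h$ is even.*

*(ii) Let $D=\sum_{k=0}^md_kS^k$, with $d_0d_m\ne0$, be a right factor of a non-zero polynomial in $H$. Then there is $g\in K$ with $d_{m-k}(-z-m)=g(z)d_k(z)$ for all $k$.*

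*Proof.* (i) On $O$ the function $A$ has no zeros and one simple pole, at $0$ or at $-\frac12$. Solve the recurrence from left to right.

Let $O=\mathbb Z$. Then $h_x$ is integral for $x\le0$. Since $A(-\epsilon)/A(\epsilon)\equiv-1$, the equation at $0$ gives $h_1\equiv h_{-1}$.

Let $O=\frac12+\mathbb Z$. The equation at $-\frac12$ gives $h_{1/2}\equiv h_{-1/2}$. The terms containing the pole in the equations at $\pm\frac12$ are then integral and congruent. Hence $h_{3/2}\equiv h_{-3/2}$.

In both cases the remaining equations at $x$ and $-x$ agree modulo $\epsilon$, and induction on $x$ applies.

(ii) By repeated use of (i), every solution of $Dh=0$ that is integral for $x\ll0$ is even. For large $x$, the reductions of $(h_x,\dots,h_{x+m})$ therefore fill an $m$-dimensional space. This space is annihilated by both $(d_k(x))_k$ and $(d_{m-k}(-x-m))_k$. So these two vectors are proportional for all large $x\in O$. ∎

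## 4. The transmutation kernel

Let $W=1+\sum_{j\ge1}\xi_jS^{-j}$ be a formal series. The transmutation property $LW=WS$ reads

$$\xi_j^+-\xi_j+b\,\xi_{j-1}+u\,\xi_{j-2}^-=0,\qquad \xi_0=1,\quad \xi_{-1}=0. \tag{4.1}$$

This can always be solved in sequences. The dual kernel of $\Theta$ is

$$B=W^{-1}\Theta W=\sum_{k\ge0}B_kS^{-k},\qquad B_0=\Theta.$$

If $F_L(\Theta)=0$, then $F_S(B)=0$. Let $F_N$ be the homogeneous part of $F$ of highest degree. Comparing powers of $S$ gives

$$F_N(S,1)B_k=\text{a linear combination over }\mathbb C\text{ of shifts of }B_0,\dots,B_{k-1}. \tag{4.2}$$

*Proof of Theorem 2.3.* In case (i) take $F=(s-t)^{m+1}$, where $m$ is the order of $\mathcal B$. In case (ii) take, for $\lambda=\omega$ and $\lambda=\omega^2$ respectively,

$$F=\prod_{|j|\le m}(s-t-j),\qquad F=(s-t)\prod_{j=1}^m\bigl((s-t)^2-2j^2(s+t)+j^4\bigr).$$

By (1.1), the band matrix $F_L(\theta)$ annihilates $\psi(\omega)$ in all rows with $n$ large. By linear independence these rows vanish.

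Work with sequences defined for large $n$. In each case $F_N=(s-t)^N$. So (4.2) shows that all $B_k$ are polynomials in $n$, including $B_0=\theta$. The relation $\theta W=WB$ gives

$$\bigl(\theta(n)-\theta(n-j)\bigr)\xi_j(n)=\sum_{i<j}\xi_i(n)B_{j-i}(n-i).$$

Hence the $\xi_j$ are rational. By (4.1) with $j=1,2$, so are $b$ and $u$. ∎

Now let $L$ be bispectral. After a translation and a scaling of $\Theta$ we may assume $\Theta=z^d+O(z^{d-2})$.

**Proposition 4.1.** *Each orbit $O$ is of one of the following two kinds.*

*(i) Tame. There are integers $e_x\ge0$, almost all zero, such that $v\bigl((L^j)_{xy}\bigr)\ge-e_x-e_y$ for all $j\ge0$ and $x,y\in O$. In this case $\operatorname{ord}_Ou\ge0$.*

*(ii) Reflecting. The orbit is special, $\bar b=b$ and $\bar u=u^+$. For large $x\in O$ there are constants $c_x\neq0$ with*

$$c_{x+1}=u(x+1)c_x,\qquad \prod_{-x<y\le x}u(y+\epsilon)=-c_x^2\epsilon^{-2}+O(\epsilon^{-1}). \tag{4.3}$$

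*In particular $\operatorname{ord}_Ou=-2$. Moreover, for every large $x_1$ there is $N$ with the following property. Suppose that $v(f_x)\geq N$ for $|x|<x_1$, and that $f_{-x}$ and $f_x-c_x\epsilon^{-1}f_{-x}$ are integral for $x\ge x_1$. Then, for all $j$,*

$$v\bigl((L^jf)_x\bigr)\ge\begin{cases}0,&x\le-x_1,\\-N,&|x|<x_1,\\-1,&x\ge x_1.\end{cases}$$

*Proof.* If $b$ and $u$ have no poles on $O$, then (i) holds with $e_x=0$.

In general, solve (4.1) on $O$ with $\xi_j=0$ for $j\geq1$ at one point to the left of all poles. Then $W$ is a lower unitriangular matrix. The rows of $W$, $W^{-1}$ and $B$ far to the left are integral. Equation (4.2) is a recurrence with constant coefficients, so induction on $k$ shows that *all* entries of $B$ are integral.

Put $\theta_x=\Theta(x+\epsilon)$. Let $\psi_x$ be the rows of $W$ and $\phi_y$ the columns of $W^{-1}$. Then

$$\psi_xB=\theta_x\psi_x,\qquad B\phi_y=\theta_y\phi_y,\qquad (L^j)_{xy}=\psi_xS^j\phi_y .$$

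Solving the first two triangular systems gives

$$v(\psi_x)\ge-\sum_{y<x}v(\theta_x-\theta_y),\qquad v(\phi_y)\ge-\sum_{x>y}v(\theta_x-\theta_y). \tag{4.4}$$

Both sums are finite.

Suppose that $\Theta(x)=\Theta(y)$ with $x\neq y$ in $O$ and $|x|$ large. Then $y=\zeta x+O(1/x)$ with $\zeta^d=1$. The imaginary parts of $x$ and $y$ are fixed, so $\zeta=\pm1$. Since $O$ is discrete, $y=-x$. Hence there are only finitely many such pairs, unless $\Theta$ is even and $O$ is special.

If there are finitely many, (4.4) gives the estimate in (i). The inequality $\operatorname{ord}_Ou\ge0$ follows from

$$(L^{x-y})_{xy}=\prod_{y<m\le x}u(m+\epsilon). \tag{4.5}$$

Now let $\Theta$ be even and $O$ special, and take $x$ large. Then $v(\theta_x-\theta_{-x})=1$. So $\psi_{-x}$ and $\phi_x$ are integral, while $\psi_x$ and $\phi_{-x}$ have at most simple poles.

The residue of $\psi_x$ is supported on $y\le-x$. It is a left eigenvector of $B$ modulo $\epsilon$ for the eigenvalue $\Theta(x)$, or it is zero. By triangularity it is a multiple of $\psi_{-x}$ modulo $\epsilon$. The same argument applies to $\phi_{-x}$. Thus there are constants $c_x,c_x'$ such that

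$$\psi_x-c_x\epsilon^{-1}\psi_{-x}\quad\text{and}\quad \phi_{-x}+c'_x\epsilon^{-1}\phi_x\quad\text{are integral.} \tag{4.6}$$

The product of these two vectors is $(c_x'-c_x)/\epsilon$, so $c_x'=c_x$.

Take residues in $\psi_{x+1}+b(x+\epsilon)\psi_x+u(x+\epsilon)\psi_{x-1}=\psi_xS$, and use the same relation at $-x$. The rows $\psi_{-x-1},\psi_{-x},\psi_{-x+1}$ are independent modulo $\epsilon$, so

$$c_{x+1}=u(-x)c_x,\qquad b(x)c_x=b(-x)c_x,\qquad c_x=u(x)c_{x-1}.$$

If $c_x=0$ for all large $x$, the orbit is tame. Otherwise $c_x\ne0$ for all large $x$, and we obtain $\bar b=b$ and $\bar u=u^+$.

By (4.6), the coefficient of $\epsilon^{-2}$ in $(L^{2x})_{x,-x}$ is $-c_x^2(L^{2x})_{-x,x}=-c_x^2$. Together with (4.5) this gives (4.3).

Finally, let $f$ be as in (ii). Since $L^j$ is a band matrix, we may truncate $f$ symmetrically. By (4.6), $\phi_xf_x+\phi_{-x}f_{-x}$ is integral for $x\ge x_1$. So $W^{-1}f$ is integral if $N$ is large. The estimates now follow from $(L^jf)_x=\psi_xS^jW^{-1}f$. ∎

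## 5. The asymptotically free solution

Let $\mathbb P=\bigcup_m\mathbb F((z^{-1/m}))$. We use the following part of the formal theory of difference equations [17], [18, Ch. 6]: *over $\mathbb P$, every difference operator of positive width has a right factor of width one.* The theory over $\mathbb C$ applies because $\mathbb F$ is isomorphic to $\mathbb C$ as a field. So (2.2) has a solution $\rho,\sigma\in\mathbb P$.

Put $\delta=\rho-\sigma$. Then

$$\delta^2=(\lambda-b)^2-4u\rho/\rho^-. \tag{5.1}$$

Make $\mathbb P$ into an $\mathcal R$-module by $S\cdot f=\rho f^+$. This amounts to acting on $f\Psi$, where $\Psi$ is a formal eigenfunction with $\Psi^+=\rho\Psi$. The operator $L$ acts as

$$\hat L=\lambda+\tfrac12(\lambda-b)(S-2+S^{-1})+\tfrac12\delta\,(S-S^{-1}). \tag{5.2}$$

We write $b_i,u_i,\delta_i$ for the coefficients of $z^i$ at infinity, with $i\geq 1$.

**Lemma 5.1.** *Condition (2.3) holds if and only if $\deg b\le2$ and $\deg\delta\le1$. In that case*

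$$\delta_1^2=b_1^2-4u_2\quad\text{if }b_2=0,\qquad \delta_1^2+b_2\delta_1+2b_2\lambda\in\mathbb C\quad\text{if }b_2\ne0. \tag{5.3}$$

*Moreover, $\hat L$ then does not raise degrees, and it multiplies the leading coefficient of a series of degree $k$ by*

$$\lambda_k=\lambda+k\delta_1-\tbinom k2b_2 .$$

*Proof.* We always have $\rho/\rho^-=1+O(1/z)$. So for $\deg b\le1$ the equivalence and (5.3) follow directly from (5.1).

Let $\deg b=2$ and $\deg\delta\le1$. From $2\rho=\lambda-b+\delta$ we get

$$\rho=-\tfrac12b_2z^2\bigl(1+\kappa/z+o(1/z)\bigr),\qquad \kappa=(b_1-\delta_1)/b_2 . \tag{5.4}$$

Hence $\rho/\rho^-=1+2/z+(3-\kappa)/z^2+o(z^{-2})$. Inserting this in (5.1) gives (2.3) and (5.3).

Conversely, let (2.3) hold with $\deg b=2$. Then (5.1) gives $\deg\delta\le\frac32$. If $\deg\delta=e>1$, then $\rho/\rho^-=1+2/z+O(z^{e-3})$. Now (5.1) gives $2e\le e+1$, a contradiction.

The last statement follows from (5.2). ∎

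**Lemma 5.2.** *A bispectral operator satisfies (2.3). A differentially bispectral operator satisfies (2.5).*

*Proof.* By Lemma 3.1, each power $\Theta^m$ satisfies $F(\hat L,\lambda)\Theta^m=0$ for some $F\ne0$. So the degrees of $\hat L^j\Theta^m$ are bounded in $j$.

Suppose that $e=\max(\deg\delta-1,\deg b-2)$ is positive. By (5.2), $\hat L$ raises every sufficiently large degree by exactly $e$. For large $m$ this is a contradiction, so Lemma 5.1 gives (2.3).

In the differential case $\hat L-\lambda$ is nilpotent on $\Theta$ and on $\Theta^2$. Hence $\lambda_d=\lambda_{2d}=\lambda$, which forces $\delta_1=b_2=0$. Now (5.3) gives (2.5). ∎

Let $L_0=S+b_0+u_0S^{-1}$ be classical. For $\mu\in\mathbb F$ put

$$M_\mu=\mathcal R\otimes_{\mathbb C[L_0]}\mathbb F,$$

where $L_0$ acts on $\mathbb F$ as $\mu$. This is a left $\mathcal R$-module with $L_0\cdot1=\mu$. It is free over $K\otimes\mathbb F$ with basis $1,S$.

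**Proposition 5.3.** *Let $L$ be a Jacobi operator with $b-b_0=O(1)$ and $u/u_0=1+O(z^{-1})$. If $\deg b=2$, assume that $u/u_0=1+O(z^{-2})$.*

*Suppose that there is a polynomial $\tau\ne0$ such that the coordinates of all the elements $L^j\tau\in M_\lambda$ have a common denominator. If $\deg b=2$ and $L_0$ is of quadratic type, assume that $\deg\tau$ is even.*

*Then $LD=D(L_0+c)$ for some $D\ne0$ and some $c\in\mathbb C$.*

*Proof.* Let $\rho,\sigma,\delta$ and $\lambda_k$ belong to $L_0$. Extend scalars to $\mathbb P$ and use the basis $1$, $E=S-\rho$. By (2.2) we have $S^{-1}E=\sigma^{-1}E$. Therefore

$$L(f+hE)=\hat Lf+(\check Lh+Cf)E,$$

where $C$ is a fixed difference operator over $\mathbb P$ and

$$\hat L=\hat L_0+(b-b_0)+(u/u_0-1)\,\sigma S^{-1},$$

$$\check L=\lambda+\tfrac12(S-2+S^{-1})(\lambda-b_0)-\tfrac12(S-S^{-1})\delta+(b-b_0)+(u/u_0-1)\,\rho^-S^{-1}.$$

The degrees of $\rho$ and $\sigma$ are at most $\max(\deg b,1)$. By Lemma 5.1 and the hypotheses, neither $\hat L$ nor $\check L$ raises degrees. So the coordinates of $L^j\tau$ have bounded degree. As they also have a common denominator, the $L^j\tau$ span a finite-dimensional space $V$ over $\mathbb F$.

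Let $k=\deg\tau$. The coefficient of $z^k$ in $f$ is a non-zero functional on $V$. The operator $L$ multiplies it by $\lambda_k+c_0$, where

$$c_0=\lim_{z\to\infty}\bigl(b-b_0+(u/u_0-1)\sigma\bigr).$$

This limit lies in $\mathbb C$. Indeed, $\sigma\sim-\frac12b_2z^2$ if $b_2\ne0$, and otherwise $\lim\sigma/z\in\mathbb C$ by (5.3). Hence there is $g\in M_\lambda$ with

$$g\ne0,\qquad Lg=(\lambda_k+c_0)g. \tag{5.5}$$

It now suffices to find a transcendental $\mu$ and a constant $c\in\mathbb C$ such that $\mu+c$ is an eigenvalue of $L$ on $M_\mu$. For then the $\mathbb C[L_0]$-linear map $D\mapsto LD-D(L_0+c)$ has a kernel after tensoring with the flat module $\mathbb F$. So it has a kernel on $\mathcal R$.

If $b_2=0$, then $\lambda_k-\lambda\in\mathbb C$, and (5.5) gives the claim with $\mu=\lambda$.

Let $b_2\ne0$. By (5.3), $\delta_1$ is transcendental and $\lambda_k$ is a quadratic polynomial in $\delta_1$. So $\lambda_k$ is transcendental, and by (5.5) it is enough to prove $M_{\lambda_k}\cong M_\lambda$.

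By Lemmas 3.1 and 3.3 we have $z^k\in\mathcal F(L_0)$. Here the parity assumption is used. So the $L_0^jz^k$ span a finite-dimensional space, and the argument for (5.5) gives $g_0\neq0$ in $M_\lambda$ with $L_0g_0=\lambda_kg_0$. The assignment $1\mapsto g_0$ defines a non-zero homomorphism $M_{\lambda_k}\to M_\lambda$.

We claim that $M_\lambda$ is irreducible over $\mathbb F(z)$. Otherwise (2.2) has a solution $\rho\in\mathbb F(z)$. By $\rho=\lambda-b_0-u_0/\rho^-$, such a solution has a pole at $y\notin\mathbb C$ exactly when it has a zero of the same order at $y-1$. So the number $\kappa$ in (5.4), which is the sum of the poles minus the sum of the zeros, lies in $\mathbb C$. Then $\delta_1\in\mathbb C$, contradicting (5.3).

Thus the homomorphism has non-zero determinant. On the exterior squares of both modules, $S$ multiplies $1\wedge S$ by $u_0^+$. So the determinant is periodic, hence constant, and the homomorphism is an isomorphism. ∎

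## 6. The classification

We first construct the classical operator and then check the hypotheses of Proposition 5.3.

*Proof of necessity in Theorem 2.1.* Let $L$ be bispectral and normalised as in §4. It satisfies (2.3) by Lemma 5.2.

**Case 1: all orbits are tame.** Let $b_0$ be the polynomial part of $b$. Since $\operatorname{ord}_Ou\geq0$ for all $O$, there is a polynomial $u_0$ with

$$u=u_0\,r/r^-,\qquad r\in K. \tag{6.1}$$

If $\deg b=2$, then $\deg u_0=4$. In that case move one zero of $u_0$ by an integer to achieve $\deg r=0$. The operator $L_0$ inherits (2.3), so it is of linear type.

**Case 2: some orbit is reflecting.** Now $u(1-z)=u(z)$. So $\operatorname{ord}_Ou=\operatorname{ord}_{-O}u$, and this number is even for special $O$. Choose the zeros of $\alpha$ as follows.

- For each pair $\{O,-O\}$ of non-special orbits, take $\operatorname{ord}_Ou$ zeros in $O$.
- On a reflecting orbit, take no zeros.
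- On a tame special orbit, take $1+\frac12\operatorname{ord}_Ou$ zeros, one of which cancels the pole of $A$ on that orbit.

With a suitable leading coefficient, $u_0=A^-\bar A$ satisfies (6.1). By (2.3), $\deg\alpha\le4$. The symmetry of $u$ and $u_0$ makes $r\bar r$ periodic, so we may take $r\bar r=1$. In particular $\deg r=0$. Put $b_0=-A-\bar A$.

On a reflecting orbit, and for $x$ large, the product

$$\Gamma_x(\epsilon)=\prod_{-x\le y<x}A(y+\epsilon)$$

has a simple pole. Let $c_x^0$ be its residue. Since $\prod_{-x<y\le x}u_0(y+\epsilon)=\Gamma_x(\epsilon)\Gamma_x(-\epsilon)$, the numbers $c^0_x$ satisfy (4.3) for $u_0$. Hence $c_x=\pm r(x)c_x^0$, with a sign that depends only on the orbit.

Replacing $r$ by $-r$ changes the sign on both special orbits. Replacing $\alpha$ by $-\alpha$ changes it on $\frac12+\mathbb Z$ only. So we can arrange that

$$c_x=r(x)\,c^0_x\quad\text{on every reflecting orbit.} \tag{6.2}$$

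If $\deg\alpha\le3$, then $b$ and $b_0$ are bounded, by (2.3) and evenness. If $\deg\alpha=4$, then $b=\pm b_0+O(1)$, and at least three zeros of $\alpha$ are not needed to cancel a pole of $A$. We make two adjustments with these zeros.

- Flip one of them if necessary, so that $b-b_0=O(1)$. This changes neither $u_0$ nor $c_x^0$.
- If $r(\infty)=-1$, replace a factor $z+a$ of $\alpha$ by $z+a+1$. Then (6.1) and (6.2) hold with $r$ multiplied by $(a-z)/(a+z)$.

So for $\deg\alpha=4$ we may assume that $r(\infty)=1$.

**The denominators.** In both cases $b_0$ and $u_0$ have no poles on tame orbits. Let $\tau$ be a polynomial that vanishes to high order at the finitely many points specified below. In Case 2 we also require $\tau=r\bar\tau$. Then $(-1)^{\deg\tau}=r(\infty)$, so the parity assumption of Proposition 5.3 holds.

Let $O$ be tame, and put $U=u_0S^{-1}$. Both $S$ and $U$ preserve the set of elements of $M_\lambda$ whose coordinates are regular on $O$. Write

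$$L^j\tau=\sum_{k\ge0}t_kS^k+\sum_{k\ge1}t_{-k}U^k .$$

For $y<x$ we have $(L^j)_{xy}=(L^j)_{yx}\prod_{y<m\le x}u(m+\epsilon)$. Together with (6.1) this gives

$$t_{y-x}(x+\epsilon)=\begin{cases}(L^j)_{xy}\,\tau(y+\epsilon),&y\ge x,\\[2pt] (L^j)_{yx}\,\tau(y+\epsilon)\,r(x+\epsilon)/r(y+\epsilon),&y<x.\end{cases}$$

Let $\tau$ vanish at each $y$ to order at least $e_y+\max\bigl(0,v(r(y+\epsilon))\bigr)$. Then the coordinates of $L^j\tau$ have a pole at $x$ of order at most $e_x+\max\bigl(0,-v(r(x+\epsilon))\bigr)$. These bounds do not depend on $j$. Taken over all tame orbits, only finitely many of them are non-zero.

Let $O$ be reflecting. Define $\gamma_x$ by $\gamma_{x+1}=A(x+\epsilon)\gamma_x$, with $\gamma_x$ a unit for $x\ll0$. The solutions of $L_0f=\lambda f$ are the vectors $f_x=\gamma_xh_x$ with $Hh=\lambda h$. Consider those that are integral for $x\ll0$.

By Lemma 3.4, $h$ is even. Since $\gamma_x=\Gamma_x\gamma_{-x}$, the expression $f_x-c_x^0\epsilon^{-1}f_{-x}$ is integral for large $x$. By (6.2) and $\tau=r\bar\tau$, the vector $\tau f$ satisfies the assumptions of Proposition 4.1(ii), provided that $\tau$ vanishes to high order at the points $|x|<x_1$.

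If $L^j\tau=g_0+g_1S$ in $M_\lambda$, then

$$(L^j\tau f)_x=g_0(x+\epsilon)f_x+g_1(x+\epsilon)f_{x+1}.$$

For $x\ll0$ the pair $(f_x,f_{x+1})$ runs through all integral pairs. For $x\gg0$ it runs through $\epsilon^{-1}$ times all integral pairs, by evenness. For each remaining $x$ it runs through a fixed lattice. By Proposition 4.1(ii), $g_0$ and $g_1$ are therefore regular outside a fixed finite subset of $O$, and have poles of bounded order there.

Proposition 5.3 now gives $LD=D(L_0+c)$. The operator $L_0+c$ is classical, and Lemma 3.2 completes the proof. ∎

*Proof of sufficiency in Theorem 2.1.* After a translation we have $LD=DL_0$ with $L_0$ classical and $D\ne0$. Take $D'$ from Lemma 3.2. Let $\mathcal A$ be the algebra generated by $L_0$ and $X$, so that $\mathcal A\subset\mathcal F(L_0)$.

It suffices to find non-zero polynomials $\tau_1,\tau_2$ with $\tau_1D\in\mathcal A$ and $D'\tau_2\in\mathcal A$. Indeed, put $\Theta=\tau_2X\tau_1$. Then $D'\Theta D\in\mathcal A$, so for some $F\neq0$

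$$0=F_{L_0}(D'\Theta D)=D'F_L(\Theta)D,$$

and hence $F_L(\Theta)=0$.

For linear type, $\mathcal A$ contains $S\pm u_0S^{-1}$. So $\tau_1$ and $\tau_2$ are found by clearing denominators.

Let $L_0$ be of quadratic type. Suppose that $\alpha$ has zeros on both special orbits. Then $\operatorname{ord}_Ou_0\ge0$ for all $O$. So Case 1 above applies to $L_0$, which is therefore equivalent to an operator of linear type.

Suppose instead that one special orbit is free of zeros. The standard step preserves this property. Applying it once if necessary, we may assume that $D$ has even width. Apply the automorphism $S\mapsto AS$, and translate $L$ by an integer so that the powers of $S$ in $D$ range from $-m$ to $m$.

By Lemma 3.4(ii), $\iota(D)=gD$ for some $g\in K$, and then $g\bar g=1$. Multiply $D$ on the left by a function $\tau_0$ with $\tau_0=g\bar\tau_0$. This conjugates $L$ by $\tau_0$, which does not affect bispectrality. Now $\iota(D)=D$, and $D'D=f(H)$ gives $\iota(D')=D'$.

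For $m\ge1$, the leading coefficients of $H^m$ and $H^mX$ form a basis of $K$ over $\mathbb C(z^2)$. By induction on $m$, every $\iota$-invariant operator is a left $\mathbb C(z^2)$-linear combination of elements of $\mathcal A$. Using $H^m$ and $XH^m$, it is also a right linear combination. Clearing denominators gives $\tau_1$ and $\tau_2$. ∎

## 7. Differential equations in the spectral variable

*Proof of Theorem 2.2.* A differentially bispectral operator satisfies (2.5) by Lemma 5.2, and the operator $L_0$ of §6 inherits this condition. Conversely, suppose that $L_0$ satisfies (2.5). Then $\operatorname{ad}L_0$ is locally nilpotent on $\mathcal A$, by Lemmas 3.1 and 3.3. So the sufficiency proof produces a power of $s-t$.

For the second statement let $L_0$ be as in §6. Thus it is of linear type, or $\alpha$ has no zero on some special orbit. From here on $\lambda\in\mathbb C$.

The solutions of (2.2) in $K$ correspond to the rank one quotients of $\mathcal R/\mathcal R(L_0-\lambda)$. Let $\Sigma$ be the set of $\lambda$ for which such a quotient exists. A Darboux transformation at $\lambda'$ preserves the isomorphism class of this module for $\lambda\ne\lambda'$, and $\lambda'$ lies in $\Sigma$ both before and after the step. So all steps take place in $\Sigma$.

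Two solutions $\rho_1,\rho_2$ give isomorphic quotients only if $\rho_1/\rho_2=f^+/f$ for some $f\in K$. If the quotients are not isomorphic, the module is their direct sum and there are no further solutions.

*Hermite operators.* Here (2.2) forces $\deg\rho=\frac12$, so $\Sigma$ is empty.

*Laguerre operators.* By (5.1), a rational $\delta$ is bounded. The coefficient of $z$ in (5.1) then determines $\lambda$ uniquely. At $\lambda_0$ we have the solutions $\rho=\gamma(z+1-r_i)$, $i=1,2$. They lead to Laguerre operators with $r_1-r_2$ changed by $\pm1$. If $r_1-r_2\notin\mathbb Z$, the two quotients are not isomorphic, so every chain of steps stays classical.

*Quadratic type.* Lemma 3.4(ii) with $m=1$ shows that $\varrho=\rho/A$ satisfies $\varrho(z)\varrho(-z-1)=1$. Hence $\varrho(\infty)=\pm1$. Let $z\to\infty$ in (2.2). We find $\Sigma\subset\{\lambda_0,\lambda_0-4a\}$ if $\deg\alpha=2$, and $\Sigma\subset\{\lambda_0\}$ if $\deg\alpha\le1$.

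Let $\deg\alpha=1$. Flipping the zero gives a second solution at $\lambda_0$, whose ratio to $A$ tends to $-1$. So there are just two solutions. Both are standard steps, and every chain stays classical.

Let $\deg\alpha=2$ and $r_1\pm r_2\notin\mathbb Z$. Flipping both zeros gives a second solution at $\lambda_0$. It gives a quotient isomorphic to the first only if $\{r_1,r_2\}=\{-r_1,-r_2\}$ modulo $\mathbb Z$. That would put one zero on each special orbit, which is excluded. Flipping a single zero interchanges $\lambda_0$ and $\lambda_0-4a$, so the same reasoning applies at the second point. Hence all steps are standard. They preserve the assumptions, so every chain stays classical.

This leaves the cases (a)–(d). ∎

Case (d) does contain non-classical operators. For $\alpha=1$ and $\lambda_0=0$ we have $H(z^2+t)=0$ for every $t\in\mathbb C$. So

$$\rho=A(z)\,\frac{(z+1)^2+t}{z^2+t},\qquad \sigma=\bar\rho$$

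solves (2.2) at $\lambda=0$. The transformed operator has

$$b=-\rho(z)-\rho(-z-1),\qquad u=\frac{\bigl((z+1)^2+t\bigr)\bigl((z-1)^2+t\bigr)}{4z^2(4z^2-1)(z^2+t)^2}.$$

It is differentially bispectral by Theorem 2.2. For generic $t$ its poles show that it is not a translate of a classical operator. A Darboux transformation preserves $\deg u$, which is $-4$ here and is $0$ or $2$ in cases (a)–(c). So this operator does not arise in those cases.

Two questions are not treated here. For orthogonal polynomials our theorems identify the recurrence operator, but we have not described the orthogonality measures. We have also left aside $q$-difference operators $\mathcal B$, for which examples can be found in [12]; see also [3] for the Askey–Wilson functions at special parameter values.
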